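# Four-connected toroidal graphs are Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Grünbaum and Nash-Williams that every 4-connected graph embeddable in the torus has a Hamilton cycle. More generally, every 4-connected set of vertices in a toroidal graph lies on a cycle.

## 1. Introduction

Graphs are finite and simple. Tutte [17] proved that 4-connected planar graphs are Hamiltonian, and Thomas and Yu [13] extended this to the projective plane. Grünbaum [5] and Nash-Williams [8] conjectured in the early 1970s that the same holds on the torus. The main previous results are these:

- 5-connected toroidal graphs are Hamiltonian (Thomas and Yu [14], after Brunet and Richter [2] for triangulations), and even Hamiltonian-connected (Kawarabayashi and Ozeki [7]).
- 4-connected toroidal graphs have Hamilton paths (Thomas, Yu and Zang [15]).
- The conjecture holds for graphs of toughness exactly one (Fujisawa, Nakamoto and Ozeki [4]), and it has been announced for triangulations [6].

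One obstacle is that an edge of a 4-connected toroidal graph need not lie on any Hamilton cycle, so the usual induction fails (see [3, 16]). We prove the conjecture.

**Theorem 1.** *Every 4-connected graph embeddable in the torus is Hamiltonian.*

Following Böhme, Harant, Kriesell, Mohr and Schmidt [1], write $\kappa_G(X)\ge4$ if $X\subseteq V(G)$ has at least five vertices and no set of at most three vertices of $G$ separates two vertices of $X$. They proved that such a set lies on a cycle when $G$ is planar [1, Theorem 2(ii)]. This also extends to the torus.

**Theorem 2.** *If $G$ embeds in the torus and $\kappa_G(X)\ge4$, then some cycle of $G$ contains $X$.*

Both theorems follow from a statement that needs no assumption of high connectivity. The *torso* of a vertex set $K$ is the graph $G[K\cup N(K)]$ with $N(K)$ made into a clique. Call a cycle $C$ *good* if every component of $G-V(C)$ has at most three neighbours and a planar torso.

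**Theorem 3.** *Every graph with a cellular embedding in the torus has a good cycle.*

*Proof of Theorems 1 and 2.* Theorem 1 is the case $X=V(G)$ of Theorem 2. For Theorem 2 we may assume that $G$ is connected and, by [1], nonplanar. Its embedding is then cellular, so it has a good cycle $C$.

If $X\not\subseteq V(C)$, some component $K$ of $G-V(C)$ meets $X$, and then $X\subseteq K\cup N(K)$. A set separating two vertices of $X$ in the torso of $K$ also separates them in $G$. So, by [1], this planar torso has a cycle through $X$. Replace each of its edges inside $N(K)$ by an arc of $C$ with the same ends and no inner vertex in $N(K)$. This gives the required cycle in $G$. ∎

**Method.** We cut the torus into a disc bounded by two geodesics with the same ends. Joining the two sides by parallel Tutte paths gives disjoint cycles in $G$. Their number is the greatest common divisor of the coordinates of a vertex of Schrijver's lattice polygon. A single "switch" merges these cycles if the disc is wide enough somewhere. An argument about the polygon shows that some choice of disc succeeds.

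We use Menger's theorem and three published results, stated below as Theorems A, B and C. The rerouting in Lemma 5 adapts a step from the Tutte-path proofs in [13, 16]. Cutting the torus along a short curve is also the starting point of [14, 15].

## 2. Tutte linkages in a disc

A *system* is a graph $H$ drawn in a closed disc and meeting the boundary only in vertices. Each boundary vertex is either a *terminal*, which has degree one, or is *dead*. Let $Z$ be the set of dead vertices.

A *pairing* is a noncrossing perfect matching of the terminals. A *linkage* for it is a family $\mathcal L$ of disjoint paths in $H-Z$ joining the pairs. The pairing is *feasible* if it has a linkage. A linkage is *Tutte* if every component of $H-Z-V(\mathcal L)$ has at most three neighbours in $H$, dead neighbours included.

**Theorem A** (Three Edge Lemma [10, 13]; see also [11]). *Let $J$ be a 2-connected plane graph with outer cycle $O$. Any three edges of $O$ lie on a cycle $C$ such that every component of $J-V(C)$ has at most three neighbours, and at most two if it meets $O$.*

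**Theorem B** (Robertson and Seymour [9]). *In a system without dead vertices, a pairing is feasible if the following holds. Every arc that joins two non-terminal boundary points and meets $H$ only in vertices contains at least as many vertices as there are pairs separated by its ends.*

**Lemma 4.** *Suppose there are exactly two terminals $a,b$. Suppose one boundary arc between them contains at most one dead vertex, and the other at most two. If there is a linkage, then there is a Tutte linkage.*

*Proof.* Add isolated dead vertices so that the boundary order is $a,z,b,t_1,t_2$. Delete $z$ and draw the edges $bt_1,t_1t_2,t_2a$ along the boundary. They lie on a common cycle, and hence on the outer cycle $O$ of a block $J$. Take the cycle $C$ through them given by Theorem A.

Then $C-\{t_1,t_2\}$ is an $a$–$b$ path. Let $K$ be a component of $H-z-V(C)$. If $K$ misses $J$, it has at most one neighbour besides $z$. Otherwise $K\cap J$ is a component of $J-V(C)$, with the same neighbours on $C$ as $K$. If such a $K$ is adjacent to $z$, then it meets $O$, since $z$ lies outside $O$. In all cases $K$ has at most three neighbours. ∎

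### Peeling off a path

Let $I$ be an open boundary arc between terminals $a,b$ that contains no terminal and at most one dead vertex. Suppose $H-Z$ has an $a$–$b$ path. Each such path divides the rest of the disc into a *near side*, containing $I$, and a *far side*.

Choose such a path $Q$ with minimal near side, and call it *nearest to $I$*. By minimality:

**(N1)** No chord of $Q$ lies on the near side, and each component of $H-Z-V(Q)$ on that side has at most one neighbour on $Q$.

So no path of $H-Z$ between two terminals enters the near side. It follows that:

**(N2)** If $P$ is a path of $H-Z$ between two terminals, then $Q$ and its near side lie in the closure of the side of $P$ containing $I$.

Let $H/Q$ be the system obtained by deleting everything on the near side and contracting $Q$ to a dead vertex.

**Lemma 5.** *Let $\pi$ be a pairing containing $ab$.*

1. *If $\pi$ is feasible in $H$, then $\pi-ab$ is feasible in $H/Q$.*
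2. *If $\pi-ab$ has a Tutte linkage in $H/Q$, then $\pi$ has one in $H$.*

*Proof.* Part 1 follows from (N2), applied to the $a$–$b$ path of a linkage.

For part 2, let $\mathcal L$ be the Tutte linkage in $H/Q$, and put $Z'=Z\cup V(\mathcal L)$. Let $\Omega$ be the closure of the region that contains $Q$ when $\mathcal L$ is removed from the disc. It is a closed disc, and its vertices in $Z'$ lie on its boundary.

Call the chords of $Q$ and the components of $H-Z'-V(Q)$ *bridges*. A bridge has at most three neighbours in $Z'$, and at most two if it is attached to $Q$.

A bridge with at least two attachments on $Q$ lies on the far side. Its *span* is the smallest subpath of $Q$ containing these attachments. By planarity, two spans are nested or edge-disjoint.

Fix a maximal span $S$. Each bridge with span $S$ supplies a path between the ends of $S$. These paths are internally disjoint, so one of them is outermost. Let $K$ be its bridge, and let $\Theta$ be the disc bounded by this path and $S$. The disc $\Theta$ contains no vertex of $Z'$.

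Let $H_S$ consist of:

- the path $Q$;
- all bridges that have span $S$ or are attached to an inner vertex of $S$, with their incident edges;
- all edges from inner vertices of $S$ to $Z'$.

Apart from $K$, each of these bridges and edges lies in $\Theta$ or on the near side. Thus they attach to $Q$ only in $S$. Moreover, $H_S$ contains at most one vertex of $Z'$ on the near side and at most two on the far side.

Apply Lemma 4 to $H_S$ in $\Omega$, with the vertices of $Z'$ dead. The resulting path differs from $Q$ only between the ends of $S$. Make this replacement for every maximal span. The replacements are internally disjoint, so we obtain an $a$–$b$ path $Q'$.

A component of $H-Z'-V(Q')$ is of one of two kinds. It may be a component left over in some $H_S$, and then it has the same neighbours in $H$ as in $H_S$. Otherwise it is an unchanged bridge with at most one attachment on $Q$. In both cases it has at most three neighbours. ∎

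An *ear* is a dead vertex, or a pair of the pairing whose terminals are consecutive boundary vertices.

**Lemma 6.** *A feasible pairing with at most three ears has a Tutte linkage.*

*Proof.* Use induction on the number of pairs. If there are none, then $|Z|\le3$ and the empty linkage is Tutte.

Otherwise there are two disjoint open boundary arcs, each joining a pair and containing no terminal. One of them contains at most one dead vertex. Contract the path nearest to it. The new dead vertex replaces an old ear, and no other ear is created. Apply Lemma 5 and induction. ∎

### The switch

Consider a system without dead vertices whose terminals, in cyclic order, are
$$\ell_1,\dots,\ell_n,r_n,\dots,r_1.$$
The *parallel pairing* consists of the pairs $\ell_ir_i$. For $p<q$, the *switch on $[p,q]$* is the pairing obtained by replacing the pairs $\ell_ir_i$ with $p\le i\le q$ by
$$\ell_p\ell_{p+1},\qquad \ell_{i+2}r_i\quad(p\le i\le q-2),\qquad r_{q-1}r_q.$$
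A switch usually has four ears. The next lemma compensates for the extra ear.

**Lemma 7.** *If the parallel pairing and a switch are both feasible, then the switch has a Tutte linkage.*

*Proof.* Use Lemma 5 to peel off the pairs with $i<p$ or $i>q$. Both pairings remain feasible. After renumbering, and adding isolated dead vertices if necessary, the boundary order is
$$A,\ell_1,\dots,\ell_n,B,r_n,\dots,r_1.$$
Here $A,B$ are dead, $n\ge2$, and the switch is on $[1,n]$. The two pairings now share no pair, so no edge joins two terminals.

Let $Q=u_0u_1\dots u_{k+1}$ be the $\ell_1$–$r_1$ path nearest to the arc containing $A$. In a linkage for the switch, denote the $\ell_1$–$\ell_2$ path by $P_0$. For $1\le i<n$, denote the path ending at $r_i$ by $P_i$.

Choose this linkage so that the common initial segment $u_0\dots u_j$ of $P_0$ and $Q$ is longest. Since terminals have degree one, $1\le j<k$. Put
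$$H^-=H-\{A,B,u_0,\dots,u_j\},$$
$$X=\{\ell_2,\dots,\ell_n,r_n\},\qquad Y=\{u_{j+1},r_1,\dots,r_{n-1}\}.$$

Suppose $H^-$ had $n$ disjoint $X$–$Y$ paths. Extend the one ending at $u_{j+1}$ along $Q$ to $\ell_1$. By planarity the result is a linkage for the switch, contrary to the choice of $j$.

So, by Menger's theorem, $X$ is separated from $Y$ in $H^-$ by a set $S=\{s_1,\dots,s_{n-1}\}$ with $s_i\in P_i$. Replacing any terminal in $S$ by its neighbour, we may assume that $S$ contains no terminal.

Let $U$ be the set of vertices reachable from $Y\setminus S$ in $H^--S$. It misses $X$ and $P_0$, and it meets $P_i$ exactly in the part after $s_i$. By (N2) applied to $P_1$, the path $Q$ misses $P_2,\dots,P_{n-1}$. Since $u_{j+1}$ and $u_{k+1}$ both belong to $Y$,
$$u_{j+1},\dots,u_{k+1}\in U\cup\{s_1\}.\tag{1}$$

**Claim.** $N(U)\subseteq S\cup\{u_j,A\}$.

First suppose an edge joins $U$ to $u_i$ with $i<j$. By (N2), $U$ lies on the side of $P_0$ containing $A$. As $P_0$ and $Q$ agree up to $u_{i+1}$, the edge leaves $Q$ on the near side. By (N1), it enters a component whose only neighbour on $Q$ is $u_i$. That component is not reachable from $Y$ in $H^-$, a contradiction.

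It remains to exclude $B$. Let $R_1,\dots,R_n$ be a parallel linkage. For $i<n$, the path $R_i$ starts outside $U$ and ends in $U$, so it meets the $n$-element set $S\cup\{u_j\}$. Both ends of $R_n$ are outside $U$. If $R_n$ met $U$, it would use two further vertices of this set, which is impossible. So $R_n$ misses $U$. By (N2), $U$ lies on the side of $R_n$ containing $A$, while $B$ lies on the other side. This proves the claim.

We now treat $U$ and its complement separately.

*Inside $U$.* Form a system from $A$, the edges incident with $U$, the paths $P_1,\dots,P_{n-1}$, and the path $u_0\dots u_j$ contracted to a dead vertex. The pairing given by $P_1,\dots,P_{n-1}$ has three ears: the two dead vertices and $r_{n-1}r_n$. Lemma 6 gives a Tutte linkage. Its $i$th path must follow $P_i$ up to $s_i$ and then run in $U$.

*Outside $U$.* Start with the union of $H-U$ and $P_1,\dots,P_{n-1}$. On the near side of $Q$, discard all components and all $A$–$Q$ edges that are not attached to one of $u_1,\dots,u_{j-1}$. By (1), the discarded parts attach only to $A,u_j,s_1$.

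The edge $u_{j-1}u_j$ is now accessible from the boundary arc between $A$ and $r_1$. Cut this edge, and lead its two halves to new terminals $t,t'$ on that arc, adjacent to $u_{j-1}$ and $u_j$ respectively. The boundary order there is
$$\dots,\ell_2,\ell_1,A,t,t',r_1,\dots.$$
Replace the pair $\ell_1\ell_2$ by $\ell_1t$ and $\ell_2t'$. The new pairing is feasible, and its only ears are $A$, $B$ and $r_{n-1}r_n$. Take a Tutte linkage by Lemma 6 and restore the cut edge. The resulting linkage contains $u_j$, and its $i$th path follows $P_i$ from $s_i$ onwards.

Combine the two linkages at the vertices $s_i$. Each remaining component is left over in one of the two systems, or was discarded, and its neighbours are unchanged. So the combined linkage is Tutte. ∎

## 3. Cutting the torus

Let $G$ be cellularly embedded in $\mathbb R^2/\mathbb Z^2$. Draw each vertex as a small disc, and call the vertex discs and the faces *nodes*.

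A *curve* is oriented, avoids the edges, and passes alternately through faces and vertex discs. Each passage from one node to the next is a *step* of length $1/2$. In the universal cover, $\operatorname{dist}(x,y)$ is the least length of a curve between the nodes $x$ and $y$.

For $a\in\mathbb Z^2$, let $\|a\|$ be the least length of a closed curve of homotopy class $a$. Equivalently, it is the least number of times such a closed curve must meet $G$. It is a positive integer when $a\ne0$.

**Theorem C** (Schrijver [12]). *There is a convex polygon $\Pi=-\Pi$ of linear functionals, with integral vertices, such that $\|a\|=\max_{w\in\Pi}w(a)$ for all $a\in\mathbb Z^2$.*

From now on, a *point of $\Pi$* means an integral functional in $\Pi$, and a *basis* means a basis of $\mathbb Z^2$. For a point $w$, put
$$s_w(a)=\|a\|-w(a)\ge0,$$
and call $a$ *tight at $w$* if $s_w(a)=0$. Also put $d(w)=\gcd(w(a),w(b))$, where $a,b$ is any basis.

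A lattice vector that is a nonnegative combination of vectors tight at $w$ is tight at $w$. We also use the following property of polygons.

**(P)** Let $a,b$ be a basis. Among the points at which $a$ is tight, let $w$ maximize $w(b)$. Then $b+ja$ is tight at $w$ for all large $j$.

### Heights and rungs

A *height function for $w$* is a function $h$ on the nodes of the cover that is integral on faces, changes by $\pm1/2$ at each step, and satisfies $h(x+a)=h(x)+w(a)$. One exists: fix a face $o$ and put
$$h(x)=\min_{a\in\mathbb Z^2}\bigl(\operatorname{dist}(o+a,x)+w(a)\bigr).$$
The minimum exists because $w(a)\ge-\|a\|$. Every height function satisfies
$$\operatorname{dist}(x,y)\ge|h(x)-h(y)|.$$

A curve is *rising* if $h$ increases at every step. This also makes sense on the torus. If $a$ is tight at $w$, then every closed curve of class $a$ and length $\|a\|$ is rising, for every height function for $w$.

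For each primitive $a$ there is a **simple** closed curve $\gamma_a$ of class $a$ and length $\|a\|$. To see this, take a shortest curve in general position and a point $w$ at which $a$ is tight. Smooth all self-crossings, respecting orientation, and discard components of length zero. The remaining curves are disjoint, simple and rising. They are therefore noncontractible, parallel and equally oriented. Their classes sum to the primitive vector $a$, so there is only one.

Now fix $w$, a height function $h$, and a primitive vector $a$ tight at $w$. Let $\Lambda,\Lambda'$ be consecutive lifts of $\gamma_a$, in either order. A *rung* is a simple rising arc $D$ that crosses the strip between them from $\Lambda$ to $\Lambda'$ and is disjoint from its translates $D+ja$, $j\ne0$.

For example, let $b$ be another primitive vector tight at $w$, and put $\gamma_b$ in general position. Any subarc of a lift of $\gamma_b$ that crosses the strip from $\Lambda$ to $\Lambda'$ is a rung.

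Given a rung $D$, let $\Gamma_j$ be the two-way infinite rising curve that follows $\Lambda$, then $D+ja$, and then $\Lambda'$. Thus $\Gamma_j=\Gamma_0+ja$. For a two-way infinite rising curve $\Gamma$ and $t\in\frac12\mathbb Z$, write $\Gamma(t)$ for its node of height $t$.

**Proposition 8.** *Let $D$ be a rung and put $d=d(w)$. If $d=1$, then $G$ has a good cycle. The same holds if there are integers $x$ and $y\ge x+d-2$, and indices $\{i,j\}=\{0,1\}$, such that*
$$\operatorname{dist}(\Gamma_i(x),\Gamma_j(y))\ge y-x+2.\tag{2}$$

*Proof.* If $D$ starts in a vertex disc, slide its start backwards along $\Lambda$ into the preceding face. Similarly, slide its end forwards along $\Lambda'$ into a face. It remains a rung, and the nodes $\Gamma_k(t)$ do not change.

The part $\Delta$ of the strip between $D$ and $D+a$ is a closed disc, and gluing its boundary gives the torus. Its boundary consists of two rising arcs, one in $\Gamma_0$ and one in $\Gamma_1$. Both run from the start of $D$ to the end of $D+a$.

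Call each passage of these arcs through a vertex disc a *port*. Each arc has one port at every half-integer height in its range.

Define a system $H$ in $\Delta$ as follows. Its inner vertices are the connected pieces of vertex discs in $\Delta$, joined by the edges of $G$. For each port, add a terminal adjacent to the piece which that port bounds. There are no dead vertices.

Each boundary interval between consecutive terminals corresponds to a face, and so has an integer height. An arc between two such intervals that meets $H$ in $k$ vertices gives a curve of length at most $k$ between the two faces. Hence $k$ is at least their height difference. By Theorem B, the parallel pairing, which joins ports of equal height, is feasible.

*Gluing.* Take a Tutte linkage of any pairing and glue $\Delta$ back together. The paths join into disjoint cycles that use every port.

The ports cut each vertex disc into pieces whose adjacency graph is a tree. All edges of this tree are used, so a nontrivial such tree is a subpath of one of the cycles. Contracting these subpaths gives the same number of disjoint cycles in $G$.

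The components left over in $G$ are exactly those left over in $H$. Each has at most three neighbours in $H$, and lies in a disc with these neighbours on its boundary. Its torso in $H$ is therefore planar. Gluing can only identify neighbours, which contracts edges of the torso. So if the gluing gives one cycle, that cycle is good.

*The parallel pairing gives $d$ cycles.* Write $\Lambda'=\Lambda+b$, where $a,b$ is a basis. In the strip, the paths at height $t$ combine into a path from $\Lambda(t)$ to
$$\Lambda'(t)=\Lambda(t-w(b))+b.$$
Heights on $\gamma_a$ are defined modulo $w(a)$. So the cycles correspond to the classes of half-integers modulo $\gcd(w(a),w(b))=d$. The parallel pairing has at most two ears, so Lemma 6 settles the case $d=1$.

*The switch.* Let $d\ge2$ and assume (2). By the triangle inequality we may decrease $y$ to $x+d-2$. The curves $\Gamma_0$ and $\Gamma_1$ have the same nodes at and beyond the two extreme heights of $\partial\Delta$. Hence (2) forces $x$ and $y$ to lie strictly between these heights.

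Call the side in $\Gamma_i$ left and the side in $\Gamma_j$ right. Consider the switch on the $d$ consecutive heights $x-\frac12,\dots,y+\frac12$. We check the condition of Theorem B for boundary intervals of heights $x',y'$.

If they are on the same side, they separate at most $|y'-x'|$ pairs. If $x'$ is on the left and $y'$ is on the right, the number of separated pairs is
$$\bigl|y'-x'+\operatorname{sgn}(x'-x)-\operatorname{sgn}(y'-y)\bigr|+\mathbf 1_{x'=x}+\mathbf 1_{y'=y}.$$
This is at most $|y'-x'|$ unless $x\le x'\le y'\le y$, when it equals $y'-x'+2$. In that case (2) gives
$$\operatorname{dist}(\Gamma_i(x'),\Gamma_j(y'))\ge(y-x+2)-(x'-x)-(y-y')=y'-x'+2.$$
So the switch is feasible. By Lemma 7 it has a Tutte linkage.

Number the switched heights $1,\dots,d$. They represent each of the $d$ parallel cycles exactly once. After gluing, the unswitched paths therefore form $d$ paths, the $k$th joining $\ell_k$ to $r_k$. The pairs $\ell_{k+2}r_k$ join the odd-numbered paths into one path and the even-numbered paths into another. The pairs $\ell_1\ell_2$ and $r_{d-1}r_d$ close these into a single cycle. ∎

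## 4. Proof of Theorem 3

**Assume throughout this section that $G$ has no good cycle.** By Proposition 8 and translation, whenever there is a rung for $w$ we have $d=d(w)\ge2$ and
$$\operatorname{dist}(\Gamma_i(x),\Gamma_{i\pm1}(y))\le y-x+1
\quad\text{for all integers }i,\ x,\ y\ge x+d-2.\tag{3}$$
We turn this into restrictions on $\Pi$, and then show that they cannot all hold.

### Restrictions on the polygon

**Lemma 9.** *Let $a,b$ be a basis with both vectors tight at $w$, and put $d=d(w)$. Then $d\ge2$. For every integer $M\ge1$ and $p=\pm(b-Ma)$,*
$$\|p\|\le M(d-1)+\max\{1,\ |w(p)-M(d-2)|\}.$$
*In particular, $s_w(p)\le M$ if $w(p)>M(d-2)$.*

*Proof.* Let $\Lambda$ be a lift of $\gamma_a$, and take a rung from $\Lambda$ to $\Lambda+b$ on a lift of $\gamma_b$. Its existence gives $d\ge2$. If it starts in the node $o$, it ends no later than $o+b$. So $o+b$ lies on $\Gamma_0$ and $o+Ma$ lies on $\Gamma_M$. Hence
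$$\|p\|\le\operatorname{dist}(\Gamma_i(x),\Gamma_j(x+w(p)))$$
for some $x\in\frac12\mathbb Z$ and some $i,j$ with $|i-j|=M$.

Put $\varepsilon=w(p)-M(d-2)$. If $x$ is an integer, apply (3) $M$ times, each time gaining height $d-2$ with length at most $d-1$. Then move a distance $|\varepsilon|$ along $\Gamma_j$.

If $x$ is not an integer, first take one step along $\Gamma_i$, upwards if $\varepsilon\ge0$ and downwards otherwise, and proceed in the same way. The total length travelled along $\Gamma_i$ and $\Gamma_j$ is then $\max\{1,|\varepsilon|\}$. ∎

Below we sometimes compare height functions $h$ for $w$ and $h+g$ for another point $u$. The difference $g$ is integer-valued and is nonincreasing along $h$-rising curves.

**Lemma 10.** *Let $a,b$ be a basis. Suppose $b$ and $b+2a$ are tight at $w$, and $w(a)>0$. Then $\Pi$ has no point $u$ with $u(a)=w(a)+1$ and $u(b)=w(b)-2$.*

*Proof.* Suppose $u$ exists, and take $h,g$ as above. Translation by $a$ increases $g$ by 1, and translation by $b$ decreases it by 2.

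Let $\Lambda$ be a lift of $\gamma_b$. Take a rung $D$ from $\Lambda$ to $\Lambda'=\Lambda+a$ on a lift of $\gamma_{b+2a}$. Here $\Gamma_1=\Gamma_0+b$. Since $b+2a$ is tight at both points, $g$ is constant on $D$. Normalize this constant to 0.

Let $\xi$ be the least height with $g(\Lambda(\xi))\le-2$. As $g=-2$ on $D+b$, monotonicity gives
$$g(\Gamma_1(x))\le-2\qquad\text{for }x\ge\xi.$$
Also $\Lambda'(y)=\Lambda(y-w(a))+a$, and $g=0$ on $D$. So
$$g(\Gamma_0(y))\ge0\qquad\text{for }y<\xi+w(a).$$

Take $x=\lceil\xi\rceil$ and $y=x+w(a)-1$. The height function $h+g$ shows that $\operatorname{dist}(\Gamma_1(x),\Gamma_0(y))\ge y-x+2$. Since $w(a)\ge d(w)$, this contradicts (3). ∎

Call $(w;a,c)$ a *critical triple* if $a,c$ is a basis, $a$ and $a+c$ are tight at $w$, $c$ is not tight at $w$, and $w(c)>0$.

**Lemma 11.** *Let $(w;a,c)$ be a critical triple.*

1. *We have $s_w(c)=1$. The functional $w'$ given by $w'(a)=w(a)-1$ and $w'(c)=w(c)+1$ is a point of $\Pi$, and $(w';c,a)$ is a critical triple.*
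2. *We have $s_w(c-a)\ge3$.*
3. *Either $w(c-a)\le0$, or $w(c-a)=d(w)\ge4$.*

*Proof.* Put $d=d(w)$. Since $w(c)\ge d$, Lemma 9 for the basis $a,a+c$ with $M=1$ gives $s_w(c)=1$.

Among the points $u$ with $u(c)=w(c)+1$, choose one maximizing $u(a)$, and write $u(a)=w(a)-q$. Since $a+c$ is tight at $w$, we have $q\ge1$.

The vector $a+qc$ is tight at both $w$ and $u$. Indeed, they take the same value on it. No point $v$ with $v(c)=w(c)+1$ takes a larger value, by the choice of $u$. Every other point has $v(c)\le w(c)$ and $v(a)\le w(a)$.

If $q\ge2$, then $a+(q-2)c$ is also tight at $w$. This contradicts Lemma 10 for the basis $c,\ a+(q-2)c$. Thus $q=1$ and $u=w'$. As $w'(a)\ge d-1>0$, part 1 follows.

Next, $c-a$ is not tight at $w'$. Otherwise Lemma 10, applied at $w'$ to the basis $a,\ c-a$, would exclude the point $w$. Since $w'(c-a)=w(c-a)+2$, part 2 follows.

Finally, part 2 and Lemma 9 with $M=2$ give $w(c-a)\le2d-4$. As $d$ divides $w(c-a)$, this proves part 3. ∎

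**Lemma 12.** *Let $a,b$ be a basis with both vectors tight at $w$. Suppose $d(w)=2$ and $w(b)<2w(a)$. Then $\Pi$ has no point $u$ with $u(a)=w(a)$ and $u(b)=w(b)-2$.*

*Proof.* Put $n=w(a)\ge2$. Take a rung from $\Lambda$ to $\Lambda'=\Lambda+b$ as in Lemma 9, starting at height $x_0$. Choose an integer $x$ with
$$x_0+w(b)\le x\le x_0+2n.$$
Then $\Gamma_0(x)=\Lambda'(x)$ and $\Gamma_2(x)=\Lambda(x)$. By (3), these two faces are at distance at most 2.

Suppose $u$ exists, and take $h,g$ as above. Since $a$ is tight at both points, $g$ is constant on each of $\Lambda,\Lambda'$. It is larger by 2 on $\Lambda$. So a shortest curve from $\Lambda'(x)$ to $\Lambda(x)$ has length 2 and is rising for $h+g$, say from height $\xi$ to height $\xi+2$.

Draw it as a simple arc from $\Lambda'$ to $\Lambda$. It shares no node with its translates by nonzero multiples of $a$. Indeed, the heights $h+g$ allow only the coincidence $\Lambda(x)=\Lambda'(x)+a$, and these two faces have different values of $h$. So it contains a rung for $u$, from $\Lambda'$ to $\Lambda$.

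The curves $\Gamma_j^*$ of this rung, parametrized by $h+g$, satisfy
$$\Gamma_0^*(\xi+2)=\Lambda(x),\qquad \Gamma_1^*(\xi+n)=\Lambda'(x)+a.$$
The values of $h$ at these faces differ by $n$, so their distance is at least $n$. But $d(u)\le n$, so (3) bounds that distance by $n-1$. ∎

**Lemma 13.** *Let $a,b$ be a basis with $\|a\|=\|b\|=n$. Then $\Pi$ does not have two points $w,u$ with $w(a)=w(b)=u(a)=n$ and $u(b)=0$.*

*Proof.* Suppose it does. Then $d(w)=n\ge2$ by Lemma 9. Put $M=\lfloor n/2\rfloor+1$ and $p=Ma-b$. We have $w(p)=(M-1)n>M(n-2)$, so Lemma 9 gives
$$n=u(p)-w(p)\le s_w(p)\le\lfloor n/2\rfloor+1.$$
Hence $n=2$, contrary to Lemma 12. ∎

### The contradiction

Let $\alpha$ be a nonzero lattice vector of least norm, and put $f=\|\alpha\|$. The vector $\alpha$ is primitive.

**Step 1: there is a critical triple $(w_0;\alpha,\sigma)$.**

Extend $\alpha$ to a basis $\alpha,e$. Among the points at which $\alpha$ is tight, let $w^\pm$ maximize the value on $\pm e$. By (P), for each sign there is a vector $m^\pm=\pm e+j\alpha$ tight at $w^\pm$. Choose it with $j$ least, which is possible because $w^\pm$ is positive on nonzero tight vectors.

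If $\|m^\pm\|>f$ for one of the signs, then $(w^\pm;\alpha,m^\pm-\alpha)$ is critical.

Otherwise $\|m^+\|=\|m^-\|=f$. Write $m^++m^-=k\alpha$. The triangle inequality gives $k\le2$.

- If $k\le1$, then $w^-(m^+)=(k-1)f\le0$. The segment from $w^+$ to $w^-$ contains a point $u$ with $u(\alpha)=f$ and $u(m^+)=0$. This contradicts Lemma 13 for the basis $\alpha,m^+$.
- If $k=2$, write $m^\pm=\alpha\pm v$, and choose a point $u$ at which $v$ is tight. Then $u(v)\ge f$ and $u(v)\pm u(\alpha)\le f$. So $u(\alpha)=0$ and $u(m^+)=f$. This contradicts Lemma 13 for the basis $m^+,\alpha$.

This completes Step 1. Put $\beta=\sigma-\alpha$ and $\tau=\sigma+\alpha$, so that
$$\sigma=\alpha+\beta,\qquad \tau=2\alpha+\beta.$$
Write points in the coordinates $(w(\alpha),w(\beta))$. By Lemma 11, for some integer $t$ the polygon contains
$$w_0=(f,t),\qquad w_1=(f-1,t+2).$$
The vectors $\alpha,\tau$ are tight at $w_0$, and $\sigma,\tau$ are tight at $w_1$. Also
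$$\|\sigma\|=f+t+1,\qquad \|\beta\|\ge t+3.$$

**Step 2: reduction to two cases.**

Since $\|\sigma\|\ge f$, we have $t\ge-1$. Since $d(w_0)\ge2$ divides $t$, in fact $t\ge0$.

If $t>0$, Lemma 11 gives $t=d(w_0)\ge4$, so $t$ divides $f$. Lemma 9 at $w_0$, applied to $\beta=\tau-2\alpha$, gives
$$f\le\|\beta\|\le2(t-1)+\max\{1,t-4\}<3t.$$
Hence $f=t$ or $f=2t$.

Since $d(w_1)=\gcd(f-1,t+2)\ge2$, the possibilities are:

- $t=0$, $d(w_1)=2$, and $f$ is odd;
- $f=t\ge4$, $d(w_1)=3$, and $f\equiv1\pmod3$;
- $f=2t$, $d(w_1)=5$, and $t\ge8$.

In each case $w_1(\beta)=t+2>2(d(w_1)-2)$. Lemma 9 at $w_1$, applied to $\beta=2\sigma-\tau$, gives
$$f\le\|\beta\|\le t+4.\tag{4}$$
This excludes the third possibility. In the first, $f=d(w_0)\ge2$, so $f=3$. We are left with
$$\text{(I)}\quad f=t\ge4,\ \ f\equiv1\pmod 3,
\qquad\qquad\text{(II)}\quad f=3,\ \ t=0.$$

**Step 3: two further points.**

Among the points at which $\sigma$ is tight, let
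$$w_2=(f-1-\mu,\ t+2+\mu)$$
maximize the value on $\beta$. The point $w_1$ and inequality (4) give $0\le\mu\le2$.

The case $f=3$, $\mu=2$ contradicts Lemma 12, applied at $w_1$ to the basis $\sigma,\tau$ with $u=w_2$. Therefore $w_2(\alpha)>0$.

Suppose $\beta$ were tight at $w_2$. Then $\mu\ge1$, because $\|\beta\|\ge t+3$. The triple $(w_2;\beta,\alpha)$ would be critical with $s_{w_2}(\alpha)=1+\mu\ge2$, contrary to Lemma 11. So $\beta$ is not tight at $w_2$, and (4) gives $\mu\le1$.

By (P), there is a least $j\ge1$ such that $\beta+j\sigma$ is tight at $w_2$. The triple $(w_2;\sigma,\beta+(j-1)\sigma)$ is critical. If $j\ge2$, Lemma 11 gives
$$d(w_2)=w_2(\beta+(j-2)\sigma)\ge\max\{4,t+2\}>f-1\ge w_2(\alpha)>0.$$
This is impossible, since $d(w_2)$ divides $w_2(\alpha)$.

Thus $j=1$. By Lemma 11, the polygon contains
$$w_3=(f-3-\mu,\ t+3+\mu),$$
and $(w_3;\beta,\sigma)$ is critical.

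**Step 4: case (I) is impossible.**

Put $k=w_3(\alpha)=f-3-\mu$. By part 3 of Lemma 11, either $k\le0$, or $k\ge4$ and $k$ divides $w_3(\beta)=k+6+2\mu$.

In the second case $(\mu,k)$ is $(0,6)$, $(1,4)$ or $(1,8)$. Then $f$ is 9, 8 or 12, and none of these is $1$ modulo 3.

In the first case $f=4$ and $\mu=1$. Then $w_2=(2,7)$ has $d(w_2)=1$, although the basis $\sigma,\beta+\sigma$ is tight at it. This contradicts Lemma 9.

**Step 5: case (II) is impossible.**

Here $w_2=(2-\mu,2+\mu)$, and $d(w_2)\ge2$ forces $\mu=0$. So
$$w_0=(3,0),\qquad w_1=w_2=(2,2),\qquad w_3=(0,3).$$
Use heights for $w_1$, where $d(w_1)=2$. Both $\tau$ and $\beta+\sigma=3\sigma-\tau$ are tight at $w_1$, with value 6. Also $w_1(\sigma)=4$.

Let $\Lambda_i=\Lambda_0+i\sigma$ be the lifts of $\gamma_\tau$. Fix a lift of $\gamma_{3\sigma-\tau}$, and let $t_i$ be the height at which it first meets $\Lambda_i$. Then
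$$t_0\le t_1\le t_2\le t_3=t_0+6.$$
This lift contains a rung from $\Lambda_i$ to $\Lambda_{i+1}$ with all heights in $[t_i,t_{i+1}]$.

Fix an integer $x$. For some $i\in\{0,1,2\}$, the open interval $(t_i,t_{i+1})$ contains no integer congruent to $x+4i$ modulo 6. Otherwise we would obtain three increasing integers in $(t_0,t_0+6)$ with consecutive differences at least 4.

Translate the corresponding rung by $-i\sigma$ and by a suitable multiple of $\tau$. This gives a rung from $\Lambda_0$ to $\Lambda_1$ with all heights in $[x-6,x]$. For this rung, $\Gamma_0(x)=\Lambda_1(x)$ and $\Gamma_1(x)=\Lambda_0(x)$. By (3) and translation,
$$\operatorname{dist}(\Lambda_i(x),\Lambda_{i+1}(x))\le1\qquad\text{for all integers }i,x.$$

The vector $\beta-\alpha=3\sigma-2\tau$ has $w_1$-value zero, so it carries $\Lambda_0(0)$ to $\Lambda_3(0)$. Hence $\|\alpha-\beta\|\le3$, and equality holds because $f=3$.

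On the basis $\alpha-\beta,\ \alpha$, the point $w_0$ takes the values $3,3$, and the point $-w_3$ takes the values $3,0$. This contradicts Lemma 13.

Both cases are impossible, so $G$ has a good cycle. This proves Theorem 3, and with it Theorems 1 and 2. ∎

**Remark.** Four cannot be lowered to three in Theorem 1, even for planar graphs. The theorem also fails on every surface of negative Euler characteristic, since the non-Hamiltonian graph $K_{4,5}$ embeds there. The only remaining closed surface is the Klein bottle, which we do not treat.
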